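\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ff}{\mathbf f}
\newcommand{\eps}{\varepsilon}

\title{Maximal estimates for weakly dispersive radial phases: Carleson's problem in dimension two and water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the Sobolev threshold for almost everywhere convergence to the initial datum for two-dimensional dispersive equations whose radial phase grows like $|\xi|^a$, $0<a<1$. Convergence holds in $H^s$ if $s>a/3$ and fails if $s<a/3$. The proof rests on a sharp weighted local energy estimate for saddle-shaped phases. For linear gravity water waves, in finite or infinite depth, the threshold is $1/6$.
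\end{abstract}

\maketitle

\section{Introduction}

We study the behaviour as $t\to0$ of the solutions of
\begin{equation}\label{eq}
\partial_t u=\frac{i}{\delta}\,g(\delta|D|)u,\qquad u(0,\cdot)=u_0,
\end{equation}
where $\delta\in(0,1]$ and $x\in\R^2$. The phase is weakly dispersive in the following sense.

\medskip
\noindent (H) The function $g:(0,\infty)\to\R$ is smooth and bounded near $0$. There are $a\in(0,1)$ and $\gamma\neq0$ such that $g_\lambda(y):=\lambda^{-a}g(\lambda y)$ tends to $\gamma y^a$ as $\lambda\to\infty$, locally uniformly on $(0,\infty)$ together with all its derivatives.
\medskip

Carleson's problem asks for which $s$ one has $u(t,x)\to u_0(x)$ almost everywhere, for every $u_0\in H^s$.

\begin{remark}
For rough data, $u(t,\cdot)$ is only defined up to a null set at each time. Our positive result gives a version of $u$ that is continuous in $t$ for almost every $x$. Our negative result involves a single sequence of times, so it does not depend on the version.
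\end{remark}

For the Schr\"odinger equation in $\R^n$ the threshold is $\frac{n}{2(n+1)}$. This is due to \cite{Car80,DK82} when $n=1$ and to \cite{Bou16,DGL17,DZ19} when $n\ge2$. The planar endpoint is the subject of the recent preprint \cite{OAI26}, and the phases $|\xi|^a$ with $a>1$ are treated in \cite{CK22}. These works rely on the convexity of the phase. For $\xi_1\xi_2$ the threshold jumps to $\frac12$, which is the trivial bound \cite{RVV06}; see also \cite{BEH21}. When $0<a<1$, the threshold on the line is $a/4$ \cite{Wal95}. In the plane the phase $|\xi|^a$ is a saddle. The condition $s>a/2$ is sufficient \cite{Cow83}, and to our knowledge the threshold was only known to lie between $a/4$ and $a/2$.

We prove three results: (i) convergence for $s>a/3$, (ii) divergence for $s<a/3$ and (iii) a sharp weighted estimate for a general class of saddles. For point (i), Theorem \ref{t:max} gives
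\[
\Big\|\sup_{|t|\le1}|u(t,\cdot)|\Big\|_{L^2(\R^2)}\le C\|u_0\|_{H^s},\qquad s>\frac a3,
\]
and the dependence on $\delta$ at high frequencies. Point (ii) is Theorem \ref{t:div}. Together they determine the threshold. We do not decide the endpoint $s=a/3$, and we do not treat dimensions $n\ge3$.

Point (iii), stated in Theorem \ref{t:weighted}, is the core of the paper. Its hypothesis resembles one in the work of Melinand \cite{Mel23} on the decay of the solutions of \eqref{eq}. There the frequencies are localized dyadically, and $g''$ is allowed to vanish as long as a higher derivative does not vanish with it. The frequencies are then sorted according to which derivative is large. We impose a similar condition on the restriction of the phase to every line of the frequency plane. The second derivative of a saddle vanishes in two directions at each point, but for $|\xi|^a$ the third derivative does not. Where the second derivative is large, the phase behaves like a convex one. Where it is small, the third derivative confines the frequencies to a rectangle with sides $h\times h^2$ at worst (Lemma \ref{l:degenerate}). These are exactly the rectangles that can be rescaled without loss. The outcome is a local energy bound of Morawetz type, as in \cite[Section 2.6]{Mel23}, in which the fixed Gaussian weight is replaced by any two-dimensional weight in space-time.

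The nondegenerate part (Subsections \ref{ss:coplanar} and \ref{ss:broad}) follows the scheme of Du, Guth and Li \cite{DGL17}, in the weighted form of \cite{DGO21}. It uses the polynomial partitioning and the broad functions of Guth \cite{Gut16,Gut18}. Lemma \ref{l:coplanar} is a variant of the refined Strichartz and decoupling estimates of \cite{DGL17,GIOW20}; see \cite{CIW24} for weighted forms. Separating the frequencies away from the flat directions of a saddle goes back to \cite{Lee06,Var05} in restriction theory, and was developed in \cite{BMV20,GO24,DW25}.

The main example comes from water waves. With the shallowness parameter $\mu\in(0,1]$, the linearized equations are
\begin{equation}\label{ww}
\partial_t\zeta=\frac{\tanh(\sqrt\mu|D|)}{\sqrt\mu}|D|\psi,\qquad \partial_t\psi=-\zeta .
\end{equation}
They correspond to $\delta=\sqrt\mu$, $g(y)=\sqrt{y\tanh y}$ and $a=\frac12$. We return to them in Subsection \ref{ss:ww}.

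\subsection*{Notations}
\begin{itemize}
\item Points of $\R^3$ are written $z=(x,t)$, and $\|f\|$ is the norm of $L^2(\R^2)$.
\item For a real phase $\phi$, we set $\E f(z)=\E_\phi f(z)=\int_{\R^2}e^{i(x\cdot\xi+t\phi(\xi))}f(\xi)\,d\xi$.
\item $\W$ is the set of locally integrable $w\ge0$ on $\R^3$ such that $\int_Bw\le r^2$ for every ball $B$ of radius $r\ge1$.
\item $\partial_e$ is the derivative along a unit vector $e$. We view $\phi''$ and $\phi'''$ as multilinear forms.
\item $X\lesssim Y$ means $X\le CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. The constants never depend on $R$, $w$ or $f$.
\item A dyadic number is an integer power of $2$. Dyadic intervals are half-open.
\end{itemize}

\section{Maximal estimates}

\subsection{Wave packet decomposition}\label{ss:packets}

Until the end of Subsection \ref{ss:broad}, $\phi$ is a \emph{model phase}. This means that $\phi$ is smooth on $\{|\xi|\le4\}$, that $\phi(0)=0$ and $\nabla\phi(0)=0$, and that
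\[
\Big\|\phi''-\begin{pmatrix}0&1\\1&0\end{pmatrix}\Big\|\le\frac12,\qquad \|\phi^{(k)}\|_{L^\infty}\le\Lambda_k\quad(k\ge3).
\]
Constants depend on $\phi$ only through the sequence $(\Lambda_k)$. We have $|\det\phi''|\ge\frac14$ and $|\nabla\phi(\xi)-\nabla\phi(\xi')|\ge\frac12|\xi-\xi'|$.

Let $f$ be supported in $\{|\xi|\le3\}$. The function $\E f$ is unchanged by convolution with a fixed Schwartz function. Hence, for $w\in\W$, $\Omega\subset\R^3$, $k\in\{2,6\}$ and every $n$,
\begin{equation}\label{const}
\int_\Omega|\E f|^kw\le C_n\int_{\R^3}|\E f|^k(1+\dist(z,\Omega))^{-n}dz .
\end{equation}
With Plancherel's identity this gives the trivial bound
\begin{equation}\label{trivial}
\int_{|t|\le R}|\E f|^2w\lesssim R\|f\|^2,\qquad R\ge1 .
\end{equation}

Fix $\eta\in(0,\frac1{100})$, let $R$ be large and put $\rho=R^{\frac12+\eta}$. Constants may depend on $\eta$. Choose a real $\varphi\in C_c^\infty((-1,1)^2)$ with $\sum_{\nu\in\Z^2}\varphi(\cdot-\nu)^2=1$. Let $f$ be supported in $\{|\xi|\le2\}$. Expanding each $f\varphi(R^{1/2}\cdot-\nu)$ in a Fourier series, we obtain
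\[
f=\sum_Tf_T,\qquad f_T(\xi)=c_TR\,e^{-ix_T\cdot\xi}\varphi\big(R^{1/2}(\xi-\xi_T)\big),
\]
where $T=(\xi_T,x_T)$ runs over $R^{-1/2}\Z^2\times R^{1/2}\Z^2$. For a set $\T$ of indices, put $f_\T=\sum_{T\in\T}f_T$. This function is supported within $3R^{-1/2}$ of the support of $f$, and
\begin{equation}\label{orth}
\|f_\T\|^2\lesssim R\sum_{T\in\T}|c_T|^2\lesssim\|f\|^2 .
\end{equation}
Define
\[
r_T(z)=|x-x_T+t\nabla\phi(\xi_T)|,\qquad N_\T(z)=\sum_{T\in\T}|c_T|^2\big(1+r_T(z)/\rho\big)^{-3}.
\]
The line $\{r_T=0\}$ is the \emph{axis} of $T$. We have $|\E f_T|\lesssim|c_T|$ everywhere. For $|t|\le2R$, integration by parts gives $|\E f_T|\le C_n|c_T|(1+R^{-1/2}r_T)^{-n}$. By the Cauchy--Schwarz inequality, for $|t|\le2R$,
\begin{equation}\label{tails}
\sum_{T\in\T,\ r_T(z)\ge\rho/2}|\E f_T(z)|\lesssim R^{-100}N_\T(z)^{1/2},\qquad
|\E f_\T(z)|^2\lesssim\#\{\xi_T:T\in\T\}\,N_\T(z).
\end{equation}

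\subsection{Tools}

We use two published results. The first is the decoupling theorem of Bourgain and Demeter in the plane \cite[Theorem 1.1 and Section 7]{BD15}.

\begin{lemma}\label{l:dec}
Let $\Lambda\ge1$ and $\ell\in(0,1]$. Let $\Gamma$ be a $C^3$ function on an interval $I$ of length at most $1$, with $\Lambda^{-1}\le|\Gamma''|\le\Lambda$ and $|\Gamma'''|\le\Lambda$. Let $I_k\subset I$ be intervals of length at most $\Lambda\ell$, such that any interval of length $\ell$ meets at most $\Lambda$ of them. If $F_k\in L^6(\R^2)$ has its Fourier support in $\{(\xi,\omega):\xi\in I_k,\ |\omega-\Gamma(\xi)|\le\Lambda\ell^2\}$, then for every $\eps>0$
\[
\Big\|\sum_kF_k\Big\|_{L^6}^2\le C_{\Lambda,\eps}\,\ell^{-\eps}\sum_k\|F_k\|_{L^6}^2 .
\]
\end{lemma}

The second comes from Guth \cite[Sections 1 and 4]{Gut16}. A polynomial is nonsingular if its gradient does not vanish on its zero set.

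\begin{lemma}\label{l:poly}
\begin{enumerate}
\item Let $W\ge0$ be integrable on $\R^3$ and let $d\ge1$. There is a nonzero polynomial $P$ of degree at most $d$, which is a product of nonsingular polynomials, such that $\{P\ne0\}$ is a union of $\sim d^3$ disjoint open sets $O_i$ and the integrals $\int_{O_i}W$ agree up to a factor $2$.
\item Let $P_0$ be a nonsingular polynomial of degree at most $d$ and let $0<\alpha<\frac1{10}$. Cut a cylinder of radius $r$ into segments of length at least $r/\alpha$. Consider the points of $\{P_0=0\}$ in the cylinder at which the tangent plane makes an angle at least $\alpha$ with the axis. These points lie in $O(d^3)$ segments.
\end{enumerate}
\end{lemma}

\subsection{Estimates for coplanar wave packets}\label{ss:coplanar}

We fix a dyadic number $\kappa$, small in terms of $(\Lambda_k)$, and set $K=\kappa^{-3}$. In this subsection and the next, constants may also depend on $\kappa$. By a \emph{cube} we mean a cube $Q$ of the grid of mesh $R^{1/2}$ that meets $B(0,R)$. Its centre is $z_Q$.

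\begin{lemma}\label{l:coplanar}
Let $|\xi_*|\le1$, let $\T$ be a set of indices with $|\xi_T-\xi_*|\le2/K$, and let $\mathcal Q$ be a family of cubes. Suppose that for each $Q\in\mathcal Q$ there are a unit vector $e$ and $\beta\in\R$ such that $|\partial_e^2\phi(\xi_*)|\ge\kappa$ and
\begin{equation}\label{coplanar}
|\partial_e\phi(\xi_T)-\beta|\le R^{-\frac12+3\eta}\quad\text{for all }T\in\T\text{ with }r_T(z_Q)\le\rho .
\end{equation}
Then
\[
\sum_{Q\in\mathcal Q}N_\T(z_Q)^{-2}\int_{2Q}|\E f_\T|^6\lesssim R^{2+40\eta}\sum_{T\in\T}|c_T|^2 .
\]
\end{lemma}

\begin{remark}
Condition \eqref{coplanar} says that the packets passing near $Q$ are almost parallel to one plane, which may depend on $Q$. The condition on $\partial_e^2\phi$ would be automatic for a uniformly convex phase.
\end{remark}

\begin{proof}
We discard the indices with $c_T=0$ and write $\mathsf c=\sum_\T|c_T|^2$. Let $J$ be the largest integer with $2^{-J-1}\ge3\eta$, and let $m=R^{\eta/(4J+4)}$. For $0\le j\le J$, let $\ell_j$ be the smallest dyadic number that is at least $R^{-1/2+2^{-j-1}}$. Then
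\[
\ell_0=1,\qquad \ell_jR^{-1/2}\le2\ell_{j+1}^2,\qquad R^{-\frac12+3\eta}\le\ell_J\le2R^{-\frac12+6\eta}.
\]
A \emph{group} of generation $j\ge1$ is a nonempty set formed by all $T\in\T$ whose $\xi_T$ lies in a given dyadic square of side $\ell_j$. The only group of generation $0$ is $\T$. For a group $G$ of generation $j$, let $\xi_G$ be the frequency of one of its elements, and set
\[
u_G=\E f_G,\qquad \|z\|_G=R^{-1/2}\max\big(|x+t\nabla\phi(\xi_G)|,\ \ell_j|t|\big).
\]
Below, $G'$ denotes a group of generation $j+1$ contained in $G$. For $T\in G$ we have
\begin{equation}\label{lip}
|r_T(z)-r_T(z')|\lesssim R^{1/2}\|z-z'\|_G,\qquad \|z\|_{G'}\lesssim\|z\|_G .
\end{equation}
In particular, $N_G=\sum_{G'}N_{G'}$ and each $N_{G'}$ vary by a bounded factor on every $\|\cdot\|_G$-ball of radius $R^\eta$. Put
\[
Y_G=\bigcup_{Q\in\mathcal Q}\{z:\|z-z_Q\|_G\le m^{2j+1}\},\qquad I_j=\sum_{G\text{ of generation }j}\int_{Y_G}|u_G|^6N_G^{-2}.
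\]
The sets $Y_G$ lie in $\{|t|\le2R\}$, and the sum to be estimated is $\lesssim I_0$. By the second bound in \eqref{tails},
\[
I_J\lesssim(\ell_J^2R)^3\int_{|t|\le2R}N_\T\lesssim R^{2+38\eta}\mathsf c .
\]
Since $m^{6J}\le R^{2\eta}$, it suffices to prove that
\begin{equation}\label{step}
I_j\lesssim m^6I_{j+1}+R^{-100}\mathsf c,\qquad 0\le j<J .
\end{equation}

\medskip
\noindent$\bullet$ Step 1: decoupling on one ball.
\medskip

Let $S$ and $S^*$ be the $\|\cdot\|_G$-balls of radii $1$ and $m$ centred at a point $z_S\in Y_G$. By \eqref{lip}, $S^*\subset Y_{G'}$ for every $G'$. We claim that
\begin{equation}\label{local}
\|u_G\|_{L^6(S)}^2\lesssim m\sum_{G'}\|u_{G'}\|_{L^6(S^*)}^2+R^{-50}N_G(z_S).
\end{equation}
Choose $Q\in\mathcal Q$ with $\|z_S-z_Q\|_G\le m^{2j+1}$, and let $(e,\beta)$ be associated with $Q$. Let $v_{G'}$ be the sum of the $\E f_T$ over those $T\in G'$ with $r_T(z_Q)\le\rho$. The other elements of $G'$ satisfy $r_T\ge\rho/2$ on $S^*$. There are at most $R^2$ indices with $r_T(z_Q)\le\rho$. Therefore
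\begin{equation}\label{errors}
|u_{G'}-v_{G'}|\lesssim R^{-100}N_{G'}(z_S)^{1/2}\ \text{ on }S^*,\qquad |v_{G'}|\lesssim R\,N_{G'}(z_S)^{1/2}\ \text{ on }\R^3 .
\end{equation}
An affine change of variables in a fixed Schwartz function gives a bounded $\chi$ such that $|\chi|\ge1$ on $S$, $\|\chi\|_{L^6(\R^3\setminus S^*)}\lesssim R^{-100}$, and $\widehat\chi$ is supported in
\[
\{(\xi,\omega):|\xi|\le R^{-1/2},\ |\omega-\xi\cdot\nabla\phi(\xi_G)|\le\ell_jR^{-1/2}\}.
\]
On the Fourier support of $\chi v_{G'}$ we then have $|\xi-\xi_*|\le3/K$ and
\begin{equation}\label{support}
|\xi-\xi_{G'}|\lesssim\ell_{j+1},\qquad|\partial_e\phi(\xi)-\beta|\lesssim\ell_{j+1},\qquad|\omega-\phi(\xi)|\lesssim\ell_{j+1}^2 .
\end{equation}

We may assume that some $v_{G'}$ is nonzero. Take orthonormal coordinates whose first vector is $e$. On $B(\xi_*,5/K)$ we have $|\partial_1\phi-\beta|\le C\kappa^3$, and on $B(\xi_*,c\kappa)$ we have $|\partial_1^2\phi|\ge\kappa/2$. Here $c$ and $C$ do not depend on $\kappa$. So, for $|\xi_2-\xi_{*,2}|\le3/K$, the equation $\partial_1\phi=\beta$ has a unique solution $\xi_1=k(\xi_2)$ in the latter disc. The function $k$ is smooth with bounded derivatives. Put
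\[
\Gamma(\xi_2)=\phi(k(\xi_2),\xi_2)-\beta k(\xi_2).
\]
Then $\Gamma''=\det\phi''/\partial_1^2\phi$, so $|\Gamma''|\sim1$ and $|\Gamma'''|\lesssim1$. Since $k(\xi_2)$ is a critical point of $\xi_1\mapsto\phi-\beta\xi_1$, the bounds \eqref{support} imply
\[
|\xi_1-k(\xi_2)|\lesssim\ell_{j+1},\qquad|\omega-\beta\xi_1-\Gamma(\xi_2)|\lesssim\ell_{j+1}^2 .
\]

Restrict $\chi v_{G'}$ to a plane $\{x_1+\beta t=\text{constant}\}$, with coordinates $(x_2,t)$. Its Fourier support lies in the image of the previous one under $(\xi,\omega)\mapsto(\xi_2,\omega-\beta\xi_1)$. It is thus within $O(\ell_{j+1}^2)$ of the graph of $\Gamma$, above an interval of length $O(\ell_{j+1})$. Each interval of length $\ell_{j+1}$ meets $O(1)$ of these intervals, because $\xi_1$ stays within $O(\ell_{j+1})$ of $k(\xi_2)$. We apply Lemma \ref{l:dec} on each plane and then Minkowski's inequality, and get
\[
\Big\|\chi\sum_{G'}v_{G'}\Big\|_{L^6}^2\lesssim m\sum_{G'}\|\chi v_{G'}\|_{L^6}^2 .
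\]
Together with \eqref{errors}, this proves \eqref{local}.

\medskip
\noindent$\bullet$ Step 2: summation.
\medskip

By H\"older's inequality and $N_G=\sum N_{G'}$,
\[
\Big(\sum_{G'}\|u_{G'}\|_{L^6(S^*)}^2\Big)^3\le N_G(z_S)^2\sum_{G'}N_{G'}(z_S)^{-2}\|u_{G'}\|_{L^6(S^*)}^6 .
\]
Hence \eqref{local} gives
\[
\int_S|u_G|^6N_G^{-2}\lesssim m^3\sum_{G'}\int_{S^*}|u_{G'}|^6N_{G'}^{-2}+R^{-150}\sum_{T\in G}|c_T|^2 .
\]
Let $z_S$ run over a maximal subset of $Y_G$ that is $1$-separated for $\|\cdot\|_G$. The balls $S$ cover $Y_G$ and there are $O(R^3)$ of them. The balls $S^*$ have overlap $O(m^3)$. Summing over $S$ and $G$ gives \eqref{step}.
\end{proof}

\subsection{Broad estimates}\label{ss:broad}

Let $\mathcal P$ be a set of at most $K^2$ labels $\tau$, each with a point $\xi_\tau$ in the closed unit disc. We consider families $\ff=(f_\tau)_{\tau\in\mathcal P}$, with $\|\ff\|^2=\sum\|f_\tau\|^2$. For a unit vector $e$ and $\beta\in\R$, set
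\[
Z(e,\beta)=\{\xi:\ |\partial_e\phi(\xi)-\beta|\le\kappa,\ |\partial_e^2\phi(\xi)|\le\kappa\}.
\]
A subset of $\mathcal P$ is \emph{exceptional} if it has the form $\{\tau:\xi_\tau\in\Omega\}$, where $\Omega$ is some $Z(e,\beta)$ or a closed disc of radius $\kappa$. For an integer $A\ge0$, define
\[
\Br_A\ff(z)=\min_{\mathcal P_1,\dots,\mathcal P_A\text{ exceptional}}\ \max_{\tau\notin\mathcal P_1\cup\dots\cup\mathcal P_A}|\E f_\tau(z)|,
\]
where an empty maximum is $0$. This function is continuous, and the definition gives
\begin{equation}\label{subadd}
\Br_{A+A'}(\ff+\ff')\le\Br_A\ff+\Br_{A'}\ff' .
\end{equation}

\begin{proposition}\label{p:broad}
For every $\eps>0$ there is an integer $A$, depending only on $\eps$, with the following property. If each $f_\tau$ is supported in $B(\xi_\tau,1/K)$, then for all $R\ge1$ and $w\in\W$
\[
\int_{|t|\le R}(\Br_A\ff)^2w\le C_{\eps,\kappa}R^{\frac23+\eps}\|\ff\|^2 .
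\]
\end{proposition}

\begin{remark}
The proposition holds for every model phase, including $\xi_1\xi_2$. It is important that $A$ does not depend on $\kappa$.
\end{remark}

\begin{proof}
We may assume $\eps<\frac15$, and we take $\eta=\eps/20$. For $R\ge(10K)^2$, let $M_A(R)$ be the best constant in
\[
\int_B(\Br_A\ff)^{3+\eta}w\le M_A(R)\|\ff\|^{3+\eta}.
\]
Here $B$ is any ball of radius $R$, $w\in\W$, and each $f_\tau$ is supported in $B(\xi_\tau,K^{-1}+8R^{-1/2})$. Clearly $M_A(R)\lesssim R^2$. We shall prove that for large $R$
\begin{equation}\label{rec}
M_{A+2}(R)\le\tfrac12M_{A+2}(R/2)+CM_A(R^{1-\eta})+CR^{25\eta}.
\end{equation}

After a modulation we may take $B=B(0,R)$, and we normalize $\|\ff\|=1$. We decompose each $f_\tau$ into wave packets. Since $8+3\le8\sqrt2$, any partial sum of packets satisfies the support condition at every scale not larger than $R/2$. Apply Lemma \ref{l:poly}(1) to $W=(\Br_{A+2}\ff)^{3+\eta}w\mathbf 1_B$, with a degree $d$ to be chosen, and put $I=\int W$. Let $\mathcal N$ be the closed $\rho$-neighbourhood of $\{P=0\}$, and let $O_i'=O_i\setminus\mathcal N$.

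\medskip
\noindent$\bullet$ Case 1: $\int_{\mathcal N}W\le I/2$.
\medskip

Let $\ff_i$ be formed by the packets such that $r_T\le\rho$ somewhere on $O_i'$. The axis of such a packet meets $O_i$, and a line meets at most $d+1$ of the sets $O_i$. By \eqref{orth}, $\sum_i\|\ff_i\|^2\lesssim d$.

Each $O_i$ carries $O(d^{-3}I)$ of the integral. So $\int_{O_i'}W\gtrsim d^{-3}I$ for $\gtrsim d^3$ indices $i$, and one of these satisfies $\|\ff_i\|\lesssim d^{-1}$. On $O_i'\cap B$ we have $\Br_{A+2}\ff\le\Br_{A+2}\ff_i+O(R^{-100})$ by \eqref{tails}. Covering $B$ by $O(1)$ balls of radius $R/2$, we find
\[
I\le C_1d^{-\eta}M_{A+2}(R/2)+C_1d^3R^{-100},
\]
with $C_1$ independent of $d$. We fix $d$ so that $C_1d^{-\eta}\le\frac12$. From now on constants may depend on $d$.

\medskip
\noindent$\bullet$ Case 2: $\int_{\mathcal N}W>I/2$.
\medskip

Cover $B$ by $O(R^{3\eta})$ balls $B_j$ of radius $R^{1-\eta}$ with bounded overlap. Call a packet \emph{transverse} for $B_j$ if the following holds for one of the nonsingular factors $P_0$ of $P$: there is a point of $\{P_0=0\}\cap2B_j$, within $3\rho$ of the axis, at which the tangent plane makes an angle at least $R^{-1/2+2\eta}$ with the axis. Write $\ff=\ff_j^{\rm tr}+\ff_j^{\rm ta}$, where $\ff_j^{\rm tr}$ collects the transverse packets.

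By Lemma \ref{l:poly}(2), each packet is transverse for $O(1)$ balls. Thus $\sum_j\|\ff_j^{\rm tr}\|^2\lesssim1$. We also have $\Br_2\ff_j^{\rm ta}\lesssim1$. By \eqref{subadd},
\[
I\lesssim M_A(R^{1-\eta})+\sum_j\int_{\mathcal N\cap B_j\cap B}(\Br_2\ff_j^{\rm ta})^3w .
\]
To obtain \eqref{rec}, it remains to bound each of the last integrals by $CR^{22\eta}$.

Fix $j$. Let $\T_\tau$ be the set of packets of $f_\tau$ that are not transverse for $B_j$. Let $u_\tau$ be the sum of the corresponding $\E f_T$, and write $N_\tau=N_{\T_\tau}$. Let $Q$ be a cube meeting $\mathcal N\cap B_j$. There are a factor $P_0$ and a point of $\{P_0=0\}\cap2B_j$ within $2\rho$ of $z_Q$. Let $(n',n_3)$ be the unit normal at this point. For every $\tau$ and every $T\in\T_\tau$ with $r_T(z_Q)\le\rho$,
\[
|n'\cdot\nabla\phi(\xi_T)-n_3|\lesssim R^{-\frac12+2\eta}.
\]
If such a packet exists, then $|n'|\gtrsim1$, and \eqref{coplanar} holds for all the sets $\T_\tau$ with $e=n'/|n'|$ and $\beta=n_3/|n'|$. If none exists, \eqref{coplanar} holds with any $(e,\beta)$.

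Call $\tau$ \emph{good} for $Q$ if $|\partial_e^2\phi(\xi_\tau)|>\kappa$. Suppose that $\tau$ is not good and that $\xi_\tau\notin Z(e,\beta)$. Then $|\partial_e\phi(\xi_\tau)-\beta|>\kappa$. Since $|\xi_T-\xi_\tau|\le2/K$, no $T\in\T_\tau$ has $r_T(z_Q)\le\rho$, and so $|u_\tau|\lesssim R^{-100}$ on $Q$. At a point $z\in Q$ we remove two exceptional sets. The first is given by $Z(e,\beta)$. The second is given by the disc centred at $\xi_{\tau_1}$, where $\tau_1$ maximizes $|u_\tau(z)|$ among the good labels. This shows that
\[
\Br_2\ff_j^{\rm ta}(z)\le\max|u_{\tau_1}(z)u_{\tau_2}(z)|^{1/2}+O(R^{-100}),
\]
where the maximum is over the pairs of good labels with $|\xi_{\tau_1}-\xi_{\tau_2}|>\kappa$.

Fix a pair with this separation and with $u_{\tau_1},u_{\tau_2}$ nonzero. Let $\mathcal Q$ be the family of cubes for which both labels are good. We abbreviate $u_i=u_{\tau_i}$ and $N_i=N_{\tau_i}$, and put
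\[
X_i(Q)=N_i(z_Q)^{-2}\int_{2Q}|u_i|^6 .
\]
H\"older's inequality, the bound $\int_Qw\lesssim R$ and \eqref{const} give
\[
\int_Q|u_1u_2|^{3/2}w\lesssim R^{1/2}X_1(Q)^{1/4}X_2(Q)^{1/4}\big(N_1(z_Q)N_2(z_Q)\big)^{1/2}+R^{-40}.
\]
By Lemma \ref{l:coplanar} and \eqref{orth}, $\sum_{\mathcal Q}X_i(Q)\lesssim R^{1+40\eta}$. The velocities of two packets $T_1\in\T_{\tau_1}$ and $T_2\in\T_{\tau_2}$ differ by at least $\kappa/4$, so
\[
\int_{\R^3}(1+r_{T_1}/\rho)^{-3}(1+r_{T_2}/\rho)^{-3}dz\lesssim\rho^3 .
\]
Hence $\sum_QN_1(z_Q)N_2(z_Q)\lesssim R^{-3/2}\int N_1N_2\lesssim R^{-2+3\eta}$. Summing over $Q$ with H\"older's inequality, we get
\[
\sum_{Q\in\mathcal Q}\int_Q|u_1u_2|^{3/2}w\lesssim R^{1/2}\big(R^{1+40\eta}\big)^{1/2}\big(R^{-2+3\eta}\big)^{1/2}+1\lesssim R^{22\eta}.
\]
There are at most $K^4$ pairs, so \eqref{rec} is proved.

\medskip
We now conclude. By induction on $k$, and for each $k$ by induction on $R$, \eqref{rec} gives
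\[
M_{2k}(R)\lesssim R^{\max(2(1-\eta)^k,\,25\eta)}.
\]
Take $A=2k$ with $2(1-\eta)^k\le25\eta$. This choice depends only on $\eps$. On a ball $B$ of radius $2R$, H\"older's inequality and $\int_Bw\le4R^2$ yield
\begin{equation}\label{ball}
\int_B(\Br_A\ff)^2w\lesssim R^{\frac23+20\eta}\|\ff\|^2 .
\end{equation}

Cover the slab $\{|t|\le R\}$ by such balls, with centres $(x_B,0)$ and $x_B\in R\Z^2$. Let $\ff_B$ be formed by the packets with $|x_T-x_B|\le20R$, so that $\sum_B\|\ff_B\|^2\lesssim\|\ff\|^2$. By \eqref{tails}, on $B$ we have $\Br_A\ff\le\Br_A\ff_B+O(R^{-100}N^{1/2})$, where $N$ is built from all the packets. Moreover $\int_{|t|\le R}Nw\lesssim\rho^2\|\ff\|^2$. Applying \eqref{ball} to each $\ff_B$ and summing proves the proposition for large $R$. For bounded $R$ it follows from \eqref{trivial}.
\end{proof}

\subsection{Weighted Morawetz type estimates}\label{ss:weighted}

Let now $\phi$ be a smooth real function on an open set $U\subset\R^2$. We assume that

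\medskip
\noindent (N) $\det\phi''<0$ on $U$, and $|\partial_e^2\phi|+|\partial_e^3\phi|>0$ on $U$ for every unit vector $e$.
\medskip

Near each point there are asymptotic coordinates \cite[Section 3-4]{dC76}. This is a smooth chart $\xi=\Xi(p)$, $p=(p_1,p_2)$, such that the vectors $X_i=\partial_{p_i}\Xi$ satisfy $\phi''(X_i,X_i)=0$. By (N), the functions
\begin{equation}\label{lower}
\det(X_1,X_2),\qquad b:=\phi''(X_1,X_2),\qquad \phi'''(X_1,X_1,X_1),\qquad\phi'''(X_2,X_2,X_2)
\end{equation}
do not vanish. We work on a compact part of one chart. Constants depend only on the size of the chart, on upper bounds for the derivatives of $\phi$ and $\Xi$, and on lower bounds for the moduli of the functions \eqref{lower}.

Let $c_0$ be a small dyadic number. A \emph{box} is a product $\theta$ of two dyadic intervals of the $p$-plane whose lengths $h_1,h_2$ satisfy
\[
h_1^2\le c_0h_2,\qquad h_2^2\le c_0h_1 .
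\]
Write $h_+=\max(h_1,h_2)$ and $h_-=\min(h_1,h_2)$, so that $h_+^2\le c_0h_-$ and $h_+\le c_0$. Let $p^0$ be the centre of $\theta$, and put $\xi^0=\Xi(p^0)$ and $b_0=b(p^0)$. Define
\[
L\tilde\xi=h_1\tilde\xi_1X_1(p^0)+h_2\tilde\xi_2X_2(p^0),\qquad
\phi_\theta(\tilde\xi)=\frac{\phi(\xi^0+L\tilde\xi)-\phi(\xi^0)-\nabla\phi(\xi^0)\cdot L\tilde\xi}{b_0h_1h_2}.
\]
The Taylor polynomial of degree $2$ of $\phi_\theta$ is $\tilde\xi_1\tilde\xi_2$. Its derivatives of order $k\ge3$ are $O_k(h_+^2/h_-)=O_k(c_0)$. So, for small $c_0$, $\phi_\theta$ is a model phase with a sequence $(\Lambda_k)$ independent of $\theta$.

We parametrize $\theta$ by $p=p^0+(h_1q_1,h_2q_2)$, with $q\in[-\frac12,\frac12)^2$. The map $q\mapsto\tilde\xi=L^{-1}(\Xi(p)-\xi^0)$ is then within $O(c_0)$ of the identity in $C^1$.

The next lemma is the only place where the third derivative is needed.

\begin{lemma}\label{l:degenerate}
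Let $c_0$ be small enough, let $\theta$ be a box, and let $Z(e,\beta)$ be defined with the phase $\phi_\theta$. Suppose $|e_1|\ge|e_2|$. If $p,p'\in\theta$ correspond to points of $Z(e,\beta)$, then
\[
|p_1-p_1'|\le C\kappa h_2/h_1,\qquad|p_2-p_2'|\le C\kappa h_2,
\]
with $C$ independent of $\kappa$ and $\theta$. If $|e_2|\ge|e_1|$, the same holds with the indices exchanged.
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $c_0$ or $\kappa$. Put $\omega=Le/(b_0h_1h_2)$ and $F(q)=\omega\cdot\nabla\phi(\Xi(p))$. Subscripts on $F$ denote derivatives in $q$. Writing $\omega=\omega_1(p)X_1(p)+\omega_2(p)X_2(p)$, we find $F_1=h_1b\,\omega_2$ and $F_2=h_2b\,\omega_1$. At the point $\tilde\xi$ corresponding to $q$,
\begin{equation}\label{F}
\partial_e\phi_\theta=F(q)-F(0),\qquad\partial_e^2\phi_\theta=2\frac{b_0}{b}F_1F_2 .
\end{equation}
Since $|\omega|\lesssim1/h_-$, the second derivatives of $F$ are $O(c_0)$. Since $F_2(0)=e_1$, we get $\frac12\le|F_2|\le2$ on the box.

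Next,
\[
F_{11}=h_1^2\big(\phi'''(X_1,X_1,\omega)+\phi''(\partial_{p_1}X_1,\omega)\big).
\]
Differentiating $\phi''(X_1,X_1)=0$ gives $\phi''(\partial_{p_1}X_1,X_1)=-\frac12\phi'''(X_1,X_1,X_1)$. With $\sigma=h_1^2/h_2$, we obtain
\begin{equation}\label{ode}
F_{11}=\sigma\alpha F_2+h_1\alpha'F_1,\qquad\alpha=\frac{\phi'''(X_1,X_1,X_1)}{2b},
\end{equation}
where $\alpha'$ is bounded. The function $\alpha F_2$ has a constant sign, and $|\alpha F_2|\sim1$.

Let $q,q'$ correspond to $p,p'$. By \eqref{F}, $|F(q)-F(q')|\le2\kappa$ and $|F_1(q)|+|F_1(q')|\lesssim\kappa$. Put $q''=(q_1',q_2)$ and $\Delta=\sigma|q_1-q_1'|$. We integrate \eqref{ode}, a linear equation for $F_1$, along the segment $[q,q'']$. This gives
\[
|F_1|\lesssim\kappa+\Delta\ \text{ on }[q,q''],\qquad\Delta\lesssim\kappa+|F_1(q'')| .
\]
The first bound implies
\[
|q_2-q_2'|\le2|F(q')-F(q'')|\lesssim\kappa+\Delta .
\]
Since $F_{12}=O(c_0)$, it follows that $|F_1(q'')|\lesssim\kappa+c_0\Delta$. For small $c_0$ we conclude that $\Delta\lesssim\kappa$, and then that $|q_2-q_2'|\lesssim\kappa$. These are the two claimed bounds.
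\end{proof}

We now fix $c_0$ and state the weighted estimate.

\begin{theorem}\label{t:weighted}
Assume (N). For every compact subset of $U$ and every $\eps>0$ there is $C>0$ such that
\[
\int_{|t|\le R}|\E_\phi f|^2w\le CR^{\frac23+\eps}\|f\|^2
\]
for all $f$ supported in that compact set, all $R\ge1$ and all $w\in\W$.
\end{theorem}

\begin{remark}
For convex phases this is the two-dimensional estimate behind \cite{DGL17,DZ19}. The condition on $\partial_e^3\phi$ cannot be dropped, since \eqref{trivial} is optimal for $\xi_1\xi_2$. The example in the proof of Theorem \ref{t:div} shows that the exponent $\frac23$ cannot be lowered.
\end{remark}

\begin{proof}
Fix $R$ and $w$. For a box $\theta$, let $\mathcal M(\theta)$ be the best constant in
\[
\int_{|t|\le R}|\E f|^2w\le\mathcal M(\theta)\|f\|^2
\]
for $f$ supported in $\Xi(\theta)$. The compact set is covered by the images of finitely many squares of side $c_0$, and these squares are boxes. So it suffices to bound $\mathcal M(\theta)$ for such a square. Let $A$ be given by Proposition \ref{p:broad}. The number $\kappa$ is chosen at the end.

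\medskip
\noindent$\bullet$ Step 1: rescaling a box.
\medskip

Put $\tilde f=|\det L|^{1/2}f(\xi^0+L\,\cdot)$ and $\tilde z=\big(L^{\top}(x+t\nabla\phi(\xi^0)),\,b_0h_1h_2t\big)$. Then $\|\tilde f\|=\|f\|$ and
\[
|\E_\phi f(z)|^2\sim h_1h_2\,|\E_{\phi_\theta}\tilde f(\tilde z)|^2 .
\]
Up to a linear map with bounded norm and bounded inverse, the preimage of a ball of radius $r\ge1$ lies in a rectangular solid with sides $O(r/h_+)$, $O(r/h_-)$ and $O(r/(h_1h_2))$. It is therefore covered by $O(1/h_+)$ balls of radius $r/h_-$. Hence the image of the measure $w\,dz$ under $z\mapsto\tilde z$ has the form $Ch_+^{-1}h_-^{-2}\,\tilde w\,d\tilde z$, with $\tilde w\in\W$.

So an estimate for $\phi_\theta$ on the time interval $|\tilde t|\le C\max(1,h_1h_2R)$ transfers to $\phi$ at the cost of a factor $Ch_-^{-1}$. Since $h_+^2\le h_-$, this factor satisfies
\begin{equation}\label{noloss}
h_-^{-1}\le(h_1h_2)^{-2/3}.
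\end{equation}
In particular, \eqref{trivial} gives
\begin{equation}\label{terminal}
\mathcal M(\theta)\lesssim(h_1h_2)^{-2/3}\qquad\text{if }h_1h_2\le1/R .
\end{equation}

\medskip
\noindent$\bullet$ Step 2: the children of a box.
\medskip

Let $h_1'$ be the largest dyadic number such that $h_1'\le h_1$ and $(h_1')^2\le c_0\kappa h_2$. Define $h_2'$ symmetrically. Then $h_i'\ge\kappa h_i$. We partition $\theta$ in three ways, into dyadic rectangles with sides
\[
h_1'\times\kappa h_2,\qquad\kappa h_1\times h_2',\qquad\kappa h_1\times\kappa h_2 .
\]
We call them the children of type 1, 2 and 3. They are all boxes. Their area is between $\kappa^2$ and $\kappa$ times that of $\theta$. A child of type 1 and a child of type 2 are either disjoint or intersect in a child of type 3.

If $h_1'<h_1$, then $4(h_1')^2>c_0\kappa h_2$, and so $\kappa h_2/h_1\le4h_1'/c_0$. In all cases $\min(h_1,\kappa h_2/h_1)\lesssim h_1'$. By Lemma \ref{l:degenerate}, the points of $\theta$ that correspond to a set $Z(e,\beta)$ lie in $O(1)$ children of type 1 or 2. The same is true for a disc of radius $\kappa$ in the variable $\tilde\xi$. These bounds do not depend on $\kappa$.

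\medskip
\noindent$\bullet$ Step 3: the recursion.
\medskip

Suppose $h_1h_2>1/R$, and let $f$ be supported in $\Xi(\theta)$. For $\Omega\subset\theta$ write $f_\Omega=f\mathbf 1_{\Xi(\Omega)}$. Cut $\theta$ into $K^2$ rectangles $\tau$ with sides $h_1/K$ and $h_2/K$. Every child is a union of such rectangles. After rescaling, $f_\tau$ is supported within $1/K$ of the point that corresponds to the centre of $\tau$. Proposition \ref{p:broad} thus applies to the rescaled family, with the phase $\phi_\theta$. Let $\mathcal B(z)$ be its broad function, written in the original variables and normalization. By Step 1 and \eqref{noloss},
\[
\int_{|t|\le R}\mathcal B^2w\le C_\kappa h_-^{-1}(h_1h_2R)^{\frac23+\eps}\|f\|^2\le C_\kappa R^{\frac23+\eps}\|f\|^2 .
\]

At a point $z$, choose $A$ exceptional sets that attain the minimum defining $\mathcal B(z)$. By Step 2, their rectangles lie in a union $\Omega$ of $O(A)$ children of types 1 and 2. Every $\tau$ outside $\Omega$ satisfies $|\E f_\tau(z)|\le\mathcal B(z)$. By inclusion and exclusion, $f_\Omega$ is a signed sum of $O(A^2)$ functions $f_{\theta'}$, with $\theta'$ a child. Therefore
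\[
|\E f|^2\le2K^4\mathcal B^2+CA^4\sum_{\theta'}|\E f_{\theta'}|^2,
\]
where the sum runs over all the children. Since $\sum_{\theta'}\|f_{\theta'}\|^2\le3\|f\|^2$, we obtain
\[
\mathcal M(\theta)\le C_\kappa R^{\frac23+\eps}+C_2A^4\max_{\theta'}\mathcal M(\theta'),
\]
with $C_2\ge2$ independent of $\kappa$.

Choose $\kappa$ so small that $C_2A^4\le\kappa^{-\eps}$. We iterate the last inequality until the area is at most $1/R$. This takes at most $1+\log R/\log(1/\kappa)$ steps. The final boxes have area $\gtrsim\kappa^2/R$, so \eqref{terminal} bounds their constants by $C_\kappa R^{2/3}$. Hence the initial square satisfies $\mathcal M(\theta)\lesssim R^{\frac23+2\eps}$. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Pointwise convergence}

We come back to radial phases.

\begin{lemma}\label{l:dyadic}
Assume (H). There is $\lambda_0\ge1$ with the following property. For every $\eps>0$ there is $C>0$ such that
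\[
\Big\|\sup_{|t|\le t_0}|e^{itg(|D|)}u_0|\Big\|\le C(\lambda^at_0)^{\frac13+\eps}\|u_0\|
\]
whenever $\lambda\ge\lambda_0$, $t_0\ge1$ and $\widehat{u_0}$ is supported in $\{\lambda/2\le|\xi|\le2\lambda\}$.
\end{lemma}

\begin{proof}
By scaling, it suffices to bound $\sup_{|t|\le R}|\E_\phi f|$ in $L^2$, where $\phi(\xi)=g_\lambda(|\xi|)$, $R=\lambda^at_0$ and $f$ is supported in $\{\frac12\le|\xi|\le2\}$.

We first check (N) on $\{\frac14<|\xi|<4\}$, uniformly for large $\lambda$. In polar coordinates $(r,\vartheta)$, the Hessian is $g_\lambda''dr^2+rg_\lambda'd\vartheta^2$. By (H), $g_\lambda'g_\lambda''<0$. The functions
\[
p_{1,2}=\vartheta\pm\int_1^r\sqrt{-\frac{g_\lambda''(y)}{y\,g_\lambda'(y)}}\,dy
\]
turn the Hessian into $rg_\lambda'\,dp_1dp_2$, so they are asymptotic coordinates. If a unit vector $e$ has radial component $c$, then
\[
\partial_e^2\phi=g_\lambda''c^2+\frac{g_\lambda'}{r}(1-c^2),\qquad
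\partial_e^3\phi=g_\lambda'''c^3+3\Big(\frac{g_\lambda''}{r}-\frac{g_\lambda'}{r^2}\Big)c(1-c^2).
\]
When $\partial_e^2\phi=0$, we therefore have
\[
\partial_e^3\phi=c^3\Big(g_\lambda'''-\frac{3(g_\lambda'')^2}{g_\lambda'}+\frac{3g_\lambda''}{r}\Big).
\]
As $\lambda\to\infty$, $c^2$ tends to $1/(2-a)$ and the last bracket tends to $2\gamma a(a-1)(2-a)r^{a-3}\neq0$. The charts converge with all their derivatives. So Theorem \ref{t:weighted} applies with a constant independent of $\lambda\ge\lambda_0$.

Choose a measurable integer-valued function $n(x)$, with $|n(x)|\le R+1$, such that $\sup_{|t|\le R}|\E f(x,t)|$ is attained in $[n(x),n(x)+1]$. The weight $w=\pi^{-1}\mathbf 1_{\{n(x)\le t\le n(x)+1\}}$ belongs to $\W$. The Sobolev embedding on a unit interval gives
\[
\Big\|\sup_{|t|\le R}|\E f|\Big\|^2\lesssim\int_{|t|\le R+2}\big(|\E f|^2+|\E(\phi f)|^2\big)w .
\]
Theorem \ref{t:weighted} bounds the right-hand side by $CR^{\frac23+2\eps}\|f\|^2$.
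\end{proof}

\begin{theorem}\label{t:max}
Assume (H) and let $s>a/3$. For every $u_0\in H^s(\R^2)$, the solution of \eqref{eq} has a version that is continuous in $t\in[-1,1]$ for almost every $x$, and
\[
\Big\|\sup_{|t|\le1}|u(t,\cdot)|\Big\|\le C_{s,\delta}\|u_0\|_{H^s},\qquad\lim_{t\to0}u(t,x)=u_0(x)\ \text{ almost everywhere}.
\]
If moreover $\widehat{u_0}$ is supported in $\{\delta|\xi|\ge\lambda_0\}$, then
\begin{equation}\label{delta}
\Big\|\sup_{|t|\le1}|u(t,\cdot)|\Big\|\le C_s\,\delta^{-\frac{1-a}{a}s}\,\big\||D|^su_0\big\|,
\end{equation}
with $C_s$ independent of $\delta\in(0,1]$.
\end{theorem}

\begin{proof}
Split $u_0$ into a part with frequencies $\delta|\xi|<\lambda_0$ and parts $u_{0,\lambda}$ with frequencies $\lambda\le\delta|\xi|<2\lambda$, where $\lambda=2^k\lambda_0$ and $k\ge0$. On the first part the phase is bounded, so the Sobolev embedding in $t$ gives the estimate.

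For the other parts we rescale $(t,x)$ by $\delta$ and use Lemma \ref{l:dyadic} with $t_0=1/\delta$. Choose $\eps$ with $\frac13+\eps<s/a$. The maximal function of $u_{0,\lambda}$ then has norm at most
\[
C(\lambda^a/\delta)^{\frac13+\eps}\|u_{0,\lambda}\|\le C\lambda^{-(s-\frac a3-a\eps)}\,\delta^{-s/a}\,\big\||\delta D|^su_{0,\lambda}\big\| .
\]
Summing over $\lambda$ gives both estimates. Each part of the solution is continuous in $(t,x)$, and the series converges in $L^2_x(C_t[-1,1])$. This yields the continuous version and the limit.
\end{proof}

\subsection{Optimality}

\begin{theorem}\label{t:div}
Assume (H) and let $0\le s<a/3$. There are $u_0\in H^s(\R^2)$, with $\widehat{u_0}=0$ near the origin, and a sequence $t_n\to0^+$ such that the solution of \eqref{eq} satisfies
\[
\limsup_{n\to\infty}|u(t_n,x)|=\infty
\]
on a set of positive measure.
\end{theorem}

\begin{remark}
For the Schr\"odinger equation, the exponent $\frac13$ comes from the arithmetic example of \cite{Bou16}. Here it comes from a single wave packet, elongated in a direction where the phase is cubic. The random summation below is the classical argument behind the maximal principles of Stein and Nikishin.
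\end{remark}

\begin{proof}
By scaling we take $\delta=1$. Fix $a'\in(3s,a)$. For large $j$, put $\lambda=2^j$, $R=\lambda^{a'}$ and $\phi(\xi)=g_\lambda(|\xi|)$. Let $\xi^0=(1,0)$ and $v=\nabla\phi(\xi^0)$, and let $e$ be a unit vector with $\partial_e^2\phi(\xi^0)=0$. By the proof of Lemma \ref{l:dyadic}, $|v\cdot e|\sim|v|\sim1$. For a small constant $c$, let
\[
\Theta=\{\xi:\ |(\xi-\xi^0)\cdot e|\le cR^{-1/3},\ |(\xi-\xi^0)\cdot e^\perp|\le cR^{-2/3}\},\qquad f=|\Theta|^{-1}\mathbf 1_\Theta .
\]
On $\Theta$, the phase differs from its tangent affine function by $O(c/R)$. Hence $|\E f(x,t)|\ge\frac12$ as soon as
\[
|t|\le2R,\qquad|(x+tv)\cdot e|\le R^{1/3},\qquad|(x+tv)\cdot e^\perp|\le R^{2/3}.
\]
The parallelogram $\Pi=\{-tv+ye^\perp:0<t\le R,\ |y|\le\frac12R^{2/3}\}$ has area $\sim R^{5/3}$. For each $x\in\Pi$ there is an integer $n\in[1,R+1]$ with $|\E f(x,n)|\ge\frac12$.

The function $U_j(t,x)=\E f(\lambda x,\lambda^at)$ solves \eqref{eq}, and $\|U_j(0)\|_{H^s}^2\lesssim\lambda^{2s-2}R$. Let $\mathcal T_j$ be the finite set of times $n\lambda^{-a}$ with $1\le n\le R+1$. Since $a'<a$, we have $\max\mathcal T_j\to0$. The set $\lambda^{-1}\Pi$ has diameter less than $1$. So the unit square is covered by $O(\lambda^2R^{-5/3})$ translates $y_{jk}+\lambda^{-1}\Pi$. With independent random signs $\epsilon_{jk}$, set
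\[
u(t,x)=\sum_j\sum_kj\,\epsilon_{jk}\,U_j(t,x-y_{jk}).
\]
Then
\[
\mathbb E\|u(0)\|_{H^s}^2\lesssim\sum_jj^2\,2^{j(2s-2a'/3)}<\infty .
\]
So almost surely $u$ is a solution with data in $H^s$.

Fix $j$ and a point $x$ of the unit square. There are $k$ and $t\in\mathcal T_j$ such that $|U_j(t,x-y_{jk})|\ge\frac12$. Whatever the other signs are, one of the two values of $\epsilon_{jk}$ gives $|u(t,x)|\ge j/2$. Hence, in the product of the square and the probability space, the set where $\max_{t\in\mathcal T_j}|u(t,x)|\ge j/2$ has measure at least $\frac12$. The set of points that belong to infinitely many of these sets also has measure at least $\frac12$. Fubini's theorem provides a suitable choice of signs, and we take for $(t_n)$ an enumeration of $\bigcup_j\mathcal T_j$.
\end{proof}

\section{Examples}

\subsection{Fractional Schr\"odinger equations}

Let $g(y)=y^a$ with $0<a<1$, and $\delta=1$. By Theorems \ref{t:max} and \ref{t:div}, the property
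\[
\lim_{t\to0}e^{it(-\Delta)^{a/2}}u_0=u_0\quad\text{almost everywhere, for all }u_0\in H^s(\R^2)
\]
holds if $s>a/3$ and fails if $s<a/3$. The case $a=\frac12$ is the linearized gravity water wave equation in infinite depth, for which the threshold is $\frac16$.

\subsection{Water waves in finite depth}\label{ss:ww}

Let $(\zeta,\psi)$ be a real solution of \eqref{ww}. The function $g(y)=\sqrt{y\tanh y}$ satisfies (H) with $a=\frac12$ and $\gamma=1$. The unknown
\[
u=\zeta-\frac{i}{\sqrt\mu}\,g(\sqrt\mu|D|)\psi
\]
solves \eqref{eq} with $\delta=\sqrt\mu$, and $\zeta=\operatorname{Re}u$.

If $s>\frac16$ and $(\zeta_0,\psi_0)\in H^s\times H^{s+\frac12}$, Theorem \ref{t:max} shows that the free surface $\zeta(t,x)$ converges to $\zeta_0(x)$ for almost every $x$. For data with frequencies $\sqrt\mu|\xi|\ge\lambda_0$, estimate \eqref{delta} reads
\[
\Big\|\sup_{|t|\le1}|\zeta(t,\cdot)|\Big\|\le C_s\,\mu^{-s/2}\Big(\big\||D|^s\zeta_0\big\|+\mu^{-1/4}\big\||D|^{s+\frac12}\psi_0\big\|\Big),
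\]
with $C_s$ independent of $\mu\in(0,1]$.

If $0\le s<\frac16$, let $u$ be given by Theorem \ref{t:div}. One of the functions $\operatorname{Re}u$ and $\operatorname{Re}(iu)$ is unbounded along $(t_n)$ on a set of positive measure. Since $\widehat{u_0}$ vanishes near the origin, this function is the free surface of a solution of \eqref{ww} with data in $H^s\times H^{s+\frac12}$. The threshold is therefore $\frac16$ for every depth.

\begin{thebibliography}{GIOW20}

\bibitem[BD15]{BD15} J. Bourgain and C. Demeter, The proof of the $l^2$ decoupling conjecture, \emph{Ann. of Math.} 182 (2015).

\bibitem[BEH21]{BEH21} A. Barron, M. B. Erdo\u gan and T. L. J. Harris, Fourier decay of fractal measures on hyperboloids, \emph{Trans. Amer. Math. Soc.} 374 (2021).

\bibitem[BMV20]{BMV20} S. Buschenhenke, D. M\"uller and A. Vargas, A Fourier restriction theorem for a perturbed hyperbolic paraboloid, \emph{Proc. London Math. Soc.} 120 (2020).

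\bibitem[Bou16]{Bou16} J. Bourgain, A note on the Schr\"odinger maximal function, \emph{J. Anal. Math.} 130 (2016).

\bibitem[Car80]{Car80} L. Carleson, Some analytic problems related to statistical mechanics, in \emph{Euclidean harmonic analysis}, Lecture Notes in Math. 779, Springer, 1980.

\bibitem[CIW24]{CIW24} A. Carbery, M. Iliopoulou and H. Wang, Some sharp inequalities of Mizohata--Takeuchi-type, \emph{Rev. Mat. Iberoam.} 40 (2024).

\bibitem[CK22]{CK22} C.-H. Cho and H. Ko, Pointwise convergence of the fractional Schr\"odinger equation in $\R^2$, \emph{Taiwanese J. Math.} 26 (2022).

\bibitem[Cow83]{Cow83} M. Cowling, Pointwise behavior of solutions to Schr\"odinger equations, in \emph{Harmonic analysis}, Lecture Notes in Math. 992, Springer, 1983.

\bibitem[dC76]{dC76} M. P. do Carmo, \emph{Differential geometry of curves and surfaces}, Prentice-Hall, 1976.

\bibitem[DGL17]{DGL17} X. Du, L. Guth and X. Li, A sharp Schr\"odinger maximal estimate in $\R^2$, \emph{Ann. of Math.} 186 (2017).

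\bibitem[DGO+21]{DGO21} X. Du, L. Guth, Y. Ou, H. Wang, B. Wilson and R. Zhang, Weighted restriction estimates and application to Falconer distance set problem, \emph{Amer. J. Math.} 143 (2021).

\bibitem[DK82]{DK82} B. Dahlberg and C. Kenig, A note on the almost everywhere behavior of solutions to the Schr\"odinger equation, in \emph{Harmonic analysis}, Lecture Notes in Math. 908, Springer, 1982.

\bibitem[DW25]{DW25} C. Demeter and S. Wu, Restriction and decoupling estimates for the hyperbolic paraboloid in $\R^3$, preprint, 2025.

\bibitem[DZ19]{DZ19} X. Du and R. Zhang, Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions, \emph{Ann. of Math.} 189 (2019).

\bibitem[GIOW20]{GIOW20} L. Guth, A. Iosevich, Y. Ou and H. Wang, On Falconer's distance set problem in the plane, \emph{Invent. Math.} 219 (2020).

\bibitem[GO24]{GO24} S. Guo and C. Oh, A restriction estimate for surfaces with negative Gaussian curvatures, \emph{Peking Math. J.} 7 (2024).

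\bibitem[Gut16]{Gut16} L. Guth, A restriction estimate using polynomial partitioning, \emph{J. Amer. Math. Soc.} 29 (2016).

\bibitem[Gut18]{Gut18} L. Guth, Restriction estimates using polynomial partitioning II, \emph{Acta Math.} 221 (2018).

\bibitem[Lee06]{Lee06} S. Lee, Bilinear restriction estimates for surfaces with curvatures of different signs, \emph{Trans. Amer. Math. Soc.} 358 (2006).

\bibitem[Mel23]{Mel23} B. Melinand, Dispersive estimates for nonhomogeneous radial phases: an application to weakly dispersive equations and water wave models, arXiv preprint, 2023.

\bibitem[Ope26]{OAI26} OpenAI, Endpoint convergence for the planar Schr\"odinger equation, preprint, 2026, github.com/openai/math.

\bibitem[RVV06]{RVV06} K. M. Rogers, A. Vargas and L. Vega, Pointwise convergence of solutions to the nonelliptic Schr\"odinger equation, \emph{Indiana Univ. Math. J.} 55 (2006).

\bibitem[Var05]{Var05} A. Vargas, Restriction theorems for a surface with negative curvature, \emph{Math. Z.} 249 (2005).

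\bibitem[Wal95]{Wal95} B. G. Walther, Maximal estimates for oscillatory integrals with concave phase, in \emph{Harmonic analysis and operator theory}, Contemp. Math. 189, Amer. Math. Soc., 1995.

\end{thebibliography}

\end{document}
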